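\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Unimodular Triangulations of Dilated Polytopes]
{Unimodular Triangulations of Dilated Polytopes:\\ A Threshold Depending Only on the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

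\begin{document}

\begin{abstract}
The lattice points in the $m$-th dilation of a $d$-dimensional lattice polytope form a $\Delta$-normal configuration as soon as $m\geq d-1$. By a theorem of Knudsen, Mumford and Waterman, they have a unimodular triangulation for some $m$. Sturmfels asked whether this, too, happens for every $m$ beyond a bound that depends only on $d$. We prove that it does. We first show that a dilation factor which works for all $d$-polytopes can be chosen coprime to any given integer. We then combine two coprime factors by triangulating an unbounded polyhedron. The triangulations are not claimed to be regular.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-dimensional lattice polytope $P\subset\R^d$ and a positive integer $m$ define the graded vector configuration $\A_m:=(mP\cap\Z^d)\times\{1\}$. A triangulation of $mP$ is {\em unimodular} if the vertices of each of its $d$-simplices form an affine basis of $\Z^d$. Such a triangulation divides the semigroup $\cone(\A_m)\cap\Z^{d+1}$ into free semigroups generated by subsets of $\A_m$. It also gives a crepant resolution of the toric singularity defined by $\cone(\A_m)$. See \cite{hpps} for a survey.

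Several weaker properties hold for all $m$ beyond a bound that depends only on $d$. If $m\geq d-1$, then $\A_m$ generates $\cone(\A_m)\cap\Z^{d+1}$ \cite{bgt}. Applying this to the simplices of a regular triangulation $\Delta$ of $P$ shows that $\A_m$ is $\Delta$-normal in the sense of Ho\c{s}ten and Thomas \cite{ht}. By the theorems of O'Shea and Thomas \cite{ot}, its toric ideal then has a Cohen-Macaulay initial ideal generated in degree at most $d+1$. Bruns and Gubeladze \cite{bg} proved that beyond a larger bound, again depending only on $d$, the polytope $mP$ is covered by unimodular simplices. For triangulations, the theorem of Knudsen, Mumford and Waterman \cite{kkms} provides a value of $m$ that depends on $P$. In the article that poses the Gr\"obner basis conjecture studied in \cite{ot}, Sturmfels asked the following.

\begin{question}\label{question} \cite[Problem 2.13]{etv}
Is there a bound $m_d$ such that $mP$ has a unimodular triangulation for every lattice polytope $P\subset\R^d$ and every integer $m\geq m_d$?
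\end{question}

For $d\leq2$ one can take $m_d=1$. For $d=3$, Kantor and Sarkaria \cite{ks} showed that $m=4$ works, and Santos and Ziegler \cite{sz} that every $m\geq6$ works. In higher dimensions, Haase, Paffenholz, Piechnik and Santos \cite{hpps} bounded one suitable $m$ in terms of $d$ and the volume of $P$. Liu \cite{liu} proved that every $m$ beyond a bound depending on $P$ works. To our knowledge Question~\ref{question} has been open for every $d\geq4$. In Section~\ref{allsection} we answer it.

\vspace{.2cm}
\noindent{\bf Theorem~\ref{main}.} For every $d$ there is an integer $m_d$ such that $mP$ has a unimodular triangulation for every $d$-dimensional lattice polytope $P$ and every integer $m\geq m_d$.
\vspace{.2cm}

The weaker question of whether a {\em single} factor works for all $d$-polytopes is raised in \cite{sz,liu}. Such a factor appears at an intermediate stage of our proof (Remark~\ref{single}). It accounts only for its own multiples, and its construction introduces denominators at every step. To reach all large $m$, including the primes, we prove two further results.

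\vspace{.2cm}
\noindent{\bf Theorem~\ref{congruence}.} For all $d$ and $N$ there is a positive integer $c\equiv1\pmod N$ such that $cP$ has a unimodular triangulation for every $d$-dimensional lattice polytope $P$.

\vspace{.2cm}
\noindent{\bf Theorem~\ref{mixing}.} For every $d$ there are positive integers $N$ and $H$ with the following property. If $P,Q\subset\R^d$ are $d$-dimensional lattice polytopes and $Q$ has a unimodular triangulation, then so does $qNP+tQ$ for all integers $q\geq1$ and $t>qH$.
\vspace{.2cm}

The proofs in \cite{kkms,hpps,liu} lower the volumes of simplices, so the number of steps depends on $P$. We lower the number of independent directions in which a simplex is long compared with the lattice. This number is at most $d$. Section~\ref{setup} sets up this induction. Section~\ref{cayleysection} carries out the inductive step for Cayley sums, and Section~\ref{unboundedsection} extends it to all simplices, and to unbounded cells, at the cost of denominators. Section~\ref{congruencesection} uses the unbounded cells to remove the denominators.

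Some of the ideas are borrowed. The construction in Section~\ref{cayleysection} is modelled on the treatment of the middle layer of a dilated tetrahedron in \cite{ks,sz}. Combining coprime dilation factors through subdivisions of a Minkowski sum is the strategy of \cite{liu}, and we use the main theorem of that paper for simplices of bounded volume.

\section{Background: Subdivisions and lattice width}\label{setup}

We write $\lin Q$ for the linear space parallel to the affine hull of $Q$. The {\em volume} of a simplex $\sigma$ with vertices in a lattice $\Lambda$ is the index in $\Lambda\cap\lin\sigma$ of the group generated by its edge vectors. A simplex of volume one is unimodular. Subdivisions are finite and face-to-face. The {\em join} $F*G$ is the convex hull of two polytopes, possibly empty, provided it has dimension $\dim F+\dim G+1$. Subdivisions of $F$ and $G$ induce a subdivision of $F*G$.

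We use two standard constructions \cite{hpps}. First, suppose the vertices in a set $W$ are {\em pulled} one after another. Then the cells with no vertex in $W$ survive, and every cell of the result is the join of such a cell (or $\emptyset$) with a simplex whose vertices are in $W$. Pulling all vertices gives a triangulation without new vertices. Second, every positive integer dilation of a complex of unimodular simplices has a unimodular refinement.

We also need the following results. Parts (1) and (2) can be found in \cite[Chapter VII]{bar}, and part (3) in \cite[Chapter VIII]{cas}.

\begin{theorem}\label{quoted}
\begin{enumerate}
\item (Minkowski) An origin-symmetric convex body in $\R^n$ with no non-zero point of $\Z^n$ has Euclidean volume at most $2^n$.
\item (Flatness) There is a non-decreasing function $\Phi\geq1$ such that every convex body in $\R^n$ with no interior point in $\Z^n$ has width at most $\Phi(n)$ with respect to some non-zero integral linear form.
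\item (Mahler) Let $D\subset\R^n$ be an origin-symmetric convex body. If $\Z^n\cap\eps D$ spans a space of dimension at most $r\leq n$, then there are $n-r$ independent integral linear forms bounded by $(n!)^2/\eps$ on $D$.
\item (Liu \cite[Theorem 1.2]{liu}) For each lattice polytope $P$ and all sufficiently large integers $c$, the polytope $cP$ has a unimodular triangulation.
\end{enumerate}
\end{theorem}

Applying part (4) to one large simplex takes care of all complexes with bounded volumes.

\begin{lemma}\label{bounded}
For all $n$ and $\nu$ there is a $c_0$ with the following property. If $\T$ is a lattice simplicial complex in $\R^n$ whose simplices have volume at most $\nu$, then $c\T$ has a unimodular refinement for every $c\geq c_0$.
\end{lemma}

\begin{proof}
Put $e=(\nu+1)!$ and $I=(\Z/e)^n$. Let $\Sigma$ be the convex hull of the unit vectors in $\R^I$, regarded as a lattice simplex for
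$$\Lambda=\Big\{x\in\tfrac1e\Z^I \,:\, \sum_{a\in I}(ex_a)\,(a,1)=0 \text{ in } (\Z/e)^{n+1}\Big\}.$$
Let $\sigma\in\T$. Its edges have lattice length less than $e$, so its vertices have distinct residues in $I$. Sending each vertex to the corresponding unit vector identifies $\sigma$ with a face of $\Sigma$. The volume of $\sigma$ divides $e$, so a combination $\sum x_v(v,1)$ of its vertices is integral exactly when $x\in\Lambda$. These identifications therefore preserve lattices, and they agree on common faces. Pull back the triangulation of $c\Sigma$ given by Theorem~\ref{quoted}(4).
\end{proof}

\begin{definition}
Let $Q$ be a polytope in a space with lattice $\Lambda$. For $0<\eps\leq1$, let $V_\eps(Q)$ be the span of $\Lambda\cap\eps(Q-Q)$. Its dimension is the {\bf rank} $\rk_\eps Q$.

Let $V\neq0$ be a rational subspace and $K\geq1$. We call $Q$ {\bf $(V,K)$-flat} if some non-zero linear form $w$ on $V$, integral on $\Lambda\cap V$, satisfies $|w|\leq K$ on $(Q-Q)\cap V$. A subdivision is $(V,K)$-flat if all its cells are. The form may vary from cell to cell.
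\end{definition}

By Theorem~\ref{quoted}(1), a lattice simplex $\sigma$ of dimension at most $n$ satisfies
\begin{equation}\label{rankzero}
\rk_\eps\sigma=0\quad\Longrightarrow\quad \operatorname{vol}\sigma\leq n!\,(2/\eps)^n.
\end{equation}
If $Q$ is $(V,K)$-flat, then every polytope in $cQ$ is $(V,cK)$-flat. If $Q\subseteq F$ and $F*G$ is a join, then
\begin{equation}\label{join}
(Q*G-Q*G)\cap\lin F=Q-Q .
\end{equation}
Hence, when $V\subseteq\lin F$, the join $Q*G$ is $(V,K)$-flat whenever $Q$ is.

A {\em pair} $(R,V)$ consists of a rational polytope $R$ and a non-zero rational subspace $V\subseteq\lin R$. It is {\em minimal} if $V\not\subseteq\lin R'$ for every proper face $R'$. If $\sigma$ is a simplex and $(\sigma,V)$ is a pair, then $\sigma$ has exactly one face $F$ with $(F,V)$ minimal. It is spanned by the vertices whose barycentric coordinates are not constant along $V$, and we call it the {\em core} of $\sigma$. The {\em type} of $(F,V)$ is the subspace $V$ written in the barycentric coordinates of $F$. The type does not record the lattice.

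\begin{lemma}\label{cores}
For all $n$ and $\eps$ there are $\eps_1\in(0,\eps]$ and a finite set of types with the following property. Let $r\geq1$, and let $\T$ be a lattice simplicial complex of dimension at most $n$ with $\rk_\eps\sigma\leq r$ for all $\sigma\in\T$. Call $\sigma$ {\em critical} if $V=V_{\eps_1}(\sigma)$ has dimension $r$.
\begin{enumerate}
\item If $\sigma$ is critical with core $F$, then the type of $(F,V)$ is in the finite set. Every simplex of $\T$ containing $F$ is critical, with the same $V$ and $F$.
\item Let $c,K\geq1$ and let $\tau\subseteq c\sigma$ be a polytope. If $\sigma$ is critical, assume that $\tau$ is $(V,K)$-flat. Then $\rk_{\eps'}\tau<r$ for $\eps'=\eps_1/(2cK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K_0=(n!)^2/\eps$ and $\eps_1=1/(2K_0)$.

(1) By (\ref{join}) we have $V_{\eps_1}(F)=V$. If $\sigma'\supseteq F$, then $V_{\eps_1}(\sigma')$ contains $V$ and has dimension at most $r$, so it equals $V$. Theorem~\ref{quoted}(3) gives $\dim F-r$ independent integral forms on $\lin F$ bounded by $K_0$ on $F-F$. They vanish at the lattice points of $\eps_1(F-F)$, so their common kernel is $V$. Their values on the edges of $F$ are integers bounded by $K_0$. This leaves finitely many types.

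(2) We have $V_{\eps'}(\tau)\subseteq V_{\eps_1}(\sigma)$, which settles the non-critical case. In the critical case, a lattice vector $u\in\eps'(\tau-\tau)$ lies in $V$ and satisfies $|w(u)|\leq\eps'K<1$. Thus $V_{\eps'}(\tau)\subseteq\ker w\subsetneq V$.
\end{proof}

\begin{example}\label{ex}
Let $T_{p,q}$ be the join of the segments $[(0,0,0),(1,0,0)]$ and $[(0,0,1),(p,q,1)]$, and fix $\eps<1$. If $p$ is large and $q=p^2+1$, then $V_\eps(T_{p,q})$ is the horizontal plane, spanned by $(0,1,0)$ and $(1,p,0)$. If $p=1$ and $q$ is large, it is the line spanned by $(0,1,0)$. In both cases the core is the whole tetrahedron.
\end{example}

New lattice points will be inserted by regular subdivisions that are defined only locally.

\begin{definition}
Let $U$ be the support of a polytopal complex. A {\bf block} in $U$ is a polytopal complex $\B$ in $U$ with a cell $M$, its {\bf center}, such that $M$ is a face of every maximal cell and the set
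$$\B^\circ:=\bigcup\{\relint B \,:\, M\subseteq B\in\B\}$$
is open in $U$. A {\bf marking} of $\B$ is a finite non-empty set $E\subset\relint M$ with a function $\omega:E\to\R_{<0}$. If $B$ is a maximal cell of $\B$, and $\ell$ is an affine function with $\ell\leq0$ on $B$ and $\ell\leq\omega$ on $E$, put
$$B_\ell:=\conv\big(\{x\in B:\ell(x)=0\}\cup\{p\in E:\ell(p)=\omega(p)\}\big).$$
\end{definition}

The sets $B_\ell$ are the cells of the regular subdivision of $B$ with heights $0$ at its vertices and $\omega$ on $E$.

\begin{lemma}\label{insertion}
Let $\KK$ be a subdivision of $U$. Take finitely many marked blocks whose sets $\B^\circ$ are disjoint and whose cells are unions of cells of $\KK$. Let $\KK'$ consist of the cells of $\KK$ that miss every $\B^\circ$. Then $\KK'$ extends to a subdivision of $U$ by cells $\eta*\kappa$, where $\eta$ is a simplex with vertices in one of the sets $E$, and $\kappa\in\KK'\cup\{\emptyset\}$. Each new cell, and each cell of $\KK'$ lying in a block, is contained in some $B_\ell$ of its block.
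\end{lemma}

\begin{proof}
The sets $\B^\circ$ are open and are unions of relative interiors of cells of $\KK$. So $\KK'$ subdivides their complement. The regular subdivisions of the cells of one block agree on common faces, and they leave intact the cells $B'\in\B$ that do not contain $M$. Pull the vertices that belong to $E$. Every cell is then a join $\eta*B'$ with $B'$ such a cell or empty. Each $B'$ is subdivided by $\KK'$, since it misses $\B^\circ$ and lies in the closure of $\B^\circ$, which misses the other open sets. Subdivide the joins accordingly.
\end{proof}

\section{Cayley sums}\label{cayleysection}

Let $(F,V)$ be a minimal pair with $F$ a simplex. We call it a {\em Cayley pair} if the distinct images of the vertices of $F$ modulo $V$ are affinely independent. The vertices with a common image then span faces $A_1,\ldots,A_k$ with
$$F=A_1*\cdots*A_k,\qquad V=\lin A_1\oplus\cdots\oplus\lin A_k .$$
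By minimality $a_i:=\dim A_i\geq1$ for all $i$. In this section we cover a dilation of $F$ by blocks, none of which contains all of the dilated faces $A_i$. This is enough to make the blocks flat.

\begin{theorem}\label{cayley}
Let $(F,V)$ be a Cayley pair with $\dim F\leq n$, and let $c\geq(n+1)^2$ be an integer. There are a subdivision $\KK$ of $cF$ and finitely many blocks covering $cF$ such that:
\begin{enumerate}
\item the vertices of $\KK$ are integer combinations of the vertices of $F$;
\item the cells of the blocks are unions of cells of $\KK$, and the sets $\B^\circ$ are disjoint subsets of $\relint cF$;
\item for every lattice $\Lambda$ containing the vertices of $F$, each block has a marking with $E\subset\Lambda$ for which all the sets $B_\ell$ are $(V,2c\,\Phi(n))$-flat.
\end{enumerate}
\end{theorem}

\begin{proof}
Order the vertices of each $A_i$. Write a point of $cF$ as a combination of the vertices of $F$ with coefficient sum $c$. Let $t_{i1},\ldots,t_{ia_i},y_i$ be the partial sums of the coefficients on $A_i$. In these coordinates $cF$ is given by
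$$0\leq t_{i1}\leq\cdots\leq t_{ia_i}\leq y_i,\qquad y_1+\cdots+y_k=c,$$
and the fibers of $y=(y_1,\ldots,y_k)$ are parallel to $V$.

Choose integers $l_i,r_i>n$ with $\sum(l_i+r_i)=c$. This is possible because $2k\leq n+1$. Put $y^0=(l_i+r_i)_i$. Every value of $y$ can be written uniquely as
$$y=\mu y^0+(\mu_1,\ldots,\mu_k),\qquad \mu\geq0,\quad\min_i\mu_i=0 .$$
The {\em chamber} $\{\mu_s=0\}$ is the simplex with vertices $y^0$ and $ce_i$ for $i\neq s$. The functions $\mu$ and $\mu_i$ are continuous, and affine on each chamber.

(i) {\em The subdivision $\KK$.} Cut the part of $cF$ over each chamber by all the hyperplanes $t_{ij}=\mu l_i$ and $t_{ij}=\mu l_i+\mu_i$. The fiber of a maximal cell is a Minkowski combination of fixed faces of the $A_i$ with coefficients $\mu l_i$, $\mu_i$ and $\mu r_i$. So the cell is the convex hull of its fibers over the vertices of the chamber. There the coefficients are integers, which proves (1).

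(ii) {\em The blocks.} Let $b=(b_1,\ldots,b_k)$ be an integer vector with $0\leq b_i\leq a_i$. Put
$$\delta_1=1-\min(b_k,1),\qquad \delta_i=\min(b_{i-1},1)\ \ (i\geq2),\qquad \theta_i=\mu l_i+\delta_i\mu_i .$$
Consider the set of points that satisfy, for all $i$,
\begin{equation}\label{block}
0\leq t_{i1}\leq\cdots\leq t_{ib_i}\leq\theta_i\leq t_{i,b_i+1}\leq\cdots\leq t_{ia_i}\leq y_i .
\end{equation}
Its parts over the $k$ chambers are the maximal cells of a polytopal complex $\B_b$. All cells of $\B_b$ are unions of cells of $\KK$.

Let $A_i^-$ be the face of $A_i$ where $t_{ij}=1$ for $j>b_i$, and $A_i^+$ the face where $t_{ij}=0$ for $j\leq b_i$. Their dimensions are $b_i$ and $a_i-b_i$. The fiber of (\ref{block}) over $y$ is $\sum_i\big(\theta_iA_i^-+(y_i-\theta_i)A_i^+\big)$. In particular, the fibers over $y^0$ and $ce_i$ are
$$M=\sum_i(l_iA_i^-+r_iA_i^+),\qquad Q_i=\begin{cases}cA_i^-&\text{if }\delta_i=1,\\ cA_i^+&\text{if }\delta_i=0.\end{cases}$$
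(If $k=1$ there is only the fiber $M$, and we take the second formula as the definition of $Q_1$.) The maximal cell over $\{\mu_s=0\}$ is the convex hull of $M$ and the $Q_i$ with $i\neq s$.

Since $\lin M=V$, the cells containing $M$ are the parts of (\ref{block}) over the faces of chambers that contain $y^0$. Hence $\B_b^\circ$ is the set where $\mu>0$ and all inequalities in (\ref{block}) are strict. Thus $\B_b$ is a block with center $M$, and $\B_b^\circ\subset\relint cF$.

Take a point over the chamber $\{\mu_s=0\}$. There $\theta_s$ does not depend on $b$, and each other $\theta_i$ depends only on $b_{i-1}$, with indices modulo $k$. So we can choose $b_s,b_{s+1},\ldots,b_{s-1}$ in turn to satisfy (\ref{block}). If the point lies in some $\B_b^\circ$, each choice is forced. Therefore the blocks cover $cF$ and (2) holds.

(iii) {\em The markings.} Fix $b$. If $Q_i=cA_i$, then $\delta_i=\min(b_i,1)$. By the definition of the $\delta_i$, this cannot hold for all $i$. Hence
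$$Z:=\frac1{2c}(Q_1+\cdots+Q_k)$$
has dimension less than $\dim V$. Lowering one of $l_i,r_i$ by $\frac12$ for each $i$ gives a polytope $M_0$ with $M=M_0+Z$. Let $g$ be a strictly convex quadratic function that is negative on $M_0$, and put
$$f(x)=\min\{g(x_0) \,:\, x_0\in M_0,\ x-x_0\in Z\}\qquad(x\in M).$$
This function is negative, convex and continuous. Let $E=\Lambda\cap\relint M$, which is non-empty since $l_i,r_i>n$, and let $\omega=f|_E$.

It suffices to treat a full-dimensional set $B_\ell$. Write $X^\ell$ for the face of a polytope $X$ on which $\ell$ is maximal. Since $g-\ell$ has a unique minimizer $x_0$ on $M_0$, the minimizers of $f-\ell$ form the set $x_0+Z^\ell$. Consider
$$S=\{x\in M \,:\, f(x)\leq\ell(x)\}.$$
This convex set contains $B_\ell\cap M$, which is non-empty. So it contains $x_0+Z^\ell$.

We claim that $S$ has width at most $\Phi(n)$ for some non-zero integral form $w$ on $V$. If $\min(f-\ell)=0$, then $S=x_0+Z^\ell$ is parallel to a proper rational subspace of $V$, and the claim is clear. If the minimum is negative, then $S$ has the dimension of $M$, and by convexity $f<\ell$ on $\relint S$. As $\ell\leq f$ on $E$, there is no lattice point in $\relint S$. The claim follows from Theorem~\ref{quoted}(2).

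Now $2cZ^\ell=\sum Q_i^\ell$, so each $Q_i^\ell$ has $w$-width at most $2c\,\Phi(n)$. The fibers of $B_\ell$ over the vertices of its chamber lie in $S$ and in the $Q_i^\ell$. Every other fiber is a convex Minkowski combination of these. So all fibers of $B_\ell$ have $w$-width at most $2c\,\Phi(n)$, which is (3).
\end{proof}

\noindent{\bf Example~\ref{ex} continued.}
With the horizontal plane, $T_{p,q}$ is a Cayley pair with $k=2$. The fiber over $y^0$ is a parallelogram, divided into four centers. Two diagonally opposite centers are joined to the whole top edge and to one bottom vertex. The other two are joined to the whole bottom edge and to one top vertex.

\section{Unbounded polyhedra}\label{unboundedsection}

Let $U\subset\R^n$ be a pointed $n$-dimensional polyhedron. A {\em product subdivision} of $U$ is a subdivision $\T$ whose cells have the form $\rho+\gamma$, where $\rho$ is a simplex, $\gamma$ is a pointed rational cone, and $\lin\rho\cap\lin\gamma=0$. The bounded cells form a simplicial complex $\T_0$. Every triangulation that refines $\T_0$ induces a product subdivision that refines $\T$.

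For a cell $\rho+\gamma$, let $\bar\rho$ be the image of $\rho$ in $\R^n/\lin\gamma$, where the lattice is the image of $\Z^n$. The {\em relative volume} of the cell is the volume of $\bar\rho$. We fix a linear form $h$, non-negative on $U$, and assume that every cone of $\T$ is generated by lattice vectors with $h=1$. The {\em height} of $\T$ is the largest value of $h$ at a vertex.

The {\em homogenization} of $U$ is the closed cone over $U\times\{1\}$. In a bounded cross-section of it, the cell $\rho+\gamma$ becomes the join of $\rho$ with a cell at infinity corresponding to $\gamma$. In this way Lemma~\ref{insertion} applies to subdivisions of $U$. The recession cone of a set $B_\ell$ consists of the recession directions of $B$ along which $\ell$ is constant.

\begin{theorem}\label{relative}
For every $n$ there are positive integers $N_0,\nu,H_0$ with the following property. If $\T$ is a lattice product subdivision in $\R^n$ of height $a$, then $N_0\T$ is refined by a lattice product subdivision $\T'$ such that:
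\begin{enumerate}
\item every cone of $\T'$ is a cone of $\T$;
\item every cell $v+\gamma$ of $N_0\T$ with a single vertex $v$ is a cell of $\T'$;
\item all relative volumes in $\T'$ are at most $\nu$;
\item $\T'$ has height at most $N_0a+H_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Say that $\T$ satisfies $(j,r,\eps)$ if its cells $\rho+\gamma$ have $\rk_\eps\bar\rho=0$ when $\dim\gamma>j$, and $\rk_\eps\bar\rho\leq r$ when $\dim\gamma=j$. Every $\T$ satisfies $(n,0,1)$. Condition $(j,0,\eps)$ implies $(j-1,n,\eps)$, and condition $(0,0,\eps)$ bounds the relative volumes by (\ref{rankzero}).

Suppose $\T$ satisfies $(j,r,\eps)$ with $r\geq1$. We will refine a dilation $D\T$ so that it satisfies $(j,r-1,\eps')$, where $D$ and $\eps'$ depend only on $n$ and $\eps$. The refinement will have properties (1) and (2), and height at most $Da+n$. The theorem follows after at most $n^2$ such steps.

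(i) {\em Cores.} Fix a cone $\gamma$ of dimension $j$ and let $\T_\gamma=\{\rho:\rho+\gamma\in\T\}$. Two translates of $\relint\gamma$ that differ by a vector of $\lin\gamma$ always meet. So $\T_\gamma$ projects isomorphically onto a lattice simplicial complex $\bar\T_\gamma$ in $\R^n/\lin\gamma$. Apply Lemma~\ref{cores} to this complex, and let $(\bar F,V)$ be the core of a critical simplex, with $F\in\T_\gamma$.

There is no cell $F+\gamma'$ with $\gamma'\supsetneq\gamma$. Otherwise $F$ would have rank zero modulo $\lin\gamma'$, and hence modulo $\lin\gamma$. Thus the cells containing $F+\gamma$ are exactly the cells $\sigma+\gamma$ with $F\subseteq\sigma\in\T_\gamma$. It follows that the open stars of the cells $F+\gamma$, for all $\gamma$ and $F$, are disjoint.

(ii) {\em Blocks in $\bar\T_\gamma$.} Let $\pi$ be the projection of $\bar F$ along $V$. We make $\pi$ simplicial in the usual way. Choose a rational triangulation of $\pi(\bar F)$ in which the image of every face of $\bar F$ is a subcomplex. The preimages of its simplices subdivide $\bar F$, and their vertices lie over vertices. Triangulate them without new vertices. The core $F'$ of each maximal simplex then forms a Cayley pair with $V$. By minimality of $(\bar F,V)$, it does not lie in the boundary of $\bar F$.

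Cover each $F'$ by the blocks of Theorem~\ref{cayley}, taken with $c=(n+1)^2$ and scaled by $1/c$. Join these blocks with the link of $F'$ in the triangulation of $\bar F$, and then with the link of $\bar F$ in $\bar\T_\gamma$. The results are blocks in $\bar\T_\gamma$ that cover all critical simplices. Their open sets are disjoint and lie in the open stars of the cores.

We make these choices once for each of the finitely many types. Then the vertices of all blocks have barycentric coordinates in $\bar\T_\gamma$ whose denominators are bounded in terms of $n$ and $\eps$.

(iii) {\em A common refinement.} Transport the blocks from $\bar\T_\gamma$ to $\T_\gamma$. Cut each simplex of $\T_0$ by all hyperplanes $\sum\alpha_vx_v=0$, where the $x_v$ are its barycentric coordinates and the $\alpha_v$ are integers with $|\alpha_v|\leq\alpha$. These cuts agree on common faces. Triangulate without new vertices, and let $\KK$ be the induced product subdivision. If $\alpha$ is large enough in terms of $n$ and $\eps$, every cell of every block is a union of cells of $\KK$.

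Dilate everything by an integer $D$, depending only on $n$ and $\eps$, that makes $\KK$ and the simplices $\frac1cF'$ integral. By Theorem~\ref{cayley}(3) and (\ref{join}), the blocks in $D\bar\T_\gamma$ have markings by lattice points for which all sets $\bar B_\ell$ are $(V,K)$-flat, where $K=2c\,\Phi(n)$.

(iv) {\em Lifting.} Let $\B$ be one of the blocks in $D\T_\gamma$, with center $M$. The polyhedra $B+\gamma$ for $B\in\B$, with their faces, form a block in $DU$ with center $M+\gamma$. Indeed, the set $\B^\circ+\relint\gamma$ is open by (i). These open sets are disjoint.

Choose linearly independent lattice vectors $g_1,\ldots,g_j\in\gamma$ with $h(g_i)=1$. Each marked point of $\bar M$ is the image of a lattice point in
$$\relint M+(0,1]g_1+\cdots+(0,1]g_j\ \subseteq\ \relint(M+\gamma).$$
Mark one such point, with the same value of $\omega$. Apply Lemma~\ref{insertion} to $D\KK$ and all the lifted blocks. The result is a lattice product subdivision refining $D\T$, of height at most $Da+n$. The cells at infinity are untouched, which gives (1). A cell with a single vertex contains no $F+\gamma$, which gives (2).

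A cell whose cone has dimension greater than $j$ lies in a cell of $D\T$ with the same cone. So it has rank zero for $\eps/D$. Now take a cell $\tau+\gamma$ with $\dim\gamma=j$. Then $\bar\tau\subseteq D\bar\sigma$ for some $\sigma\in\T_\gamma$. If $\bar\sigma$ is critical, the cell lies in a set $(B+\gamma)_\ell$. Then $\ell$ is constant along $\gamma$ and descends to the quotient, so $\bar\tau\subseteq\bar B_\ell$ is $(V,K)$-flat. In either case Lemma~\ref{cores}(2) gives $\rk_{\eps'}\bar\tau<r$ for $\eps'=\eps_1/(2DK)$.
\end{proof}

\begin{remark}\label{single}
When $U$ is a polytope, Theorem~\ref{relative} and Lemma~\ref{bounded} give one dilation factor that works in dimension $n$. Steps (ii) and (iii) give no control over its prime divisors.
\end{remark}

\noindent{\bf Example~\ref{ex} continued.}
The projection of $cT_{1,q}$ along $(0,1,0)$ is the square $[0,c]^2$, and two edges project onto its diagonals. Step (ii) requires a vertex over the point where the diagonals cross. For odd $c$ there is no lattice point over it.

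\section{Dilation factors in a congruence class}\label{congruencesection}

In this section we fix a positive integer $N$, and call a positive integer {\em admissible} if it is congruent to $1$ modulo $N$. We repeat the induction on the rank with admissible dilations only. Theorem~\ref{relative} will be applied to a cone, which is unchanged by dilation. So the factor $N_0$ will not appear in the result.

\begin{lemma}\label{collar}
For every $d$ there are $c_0$ and $\nu$ with the following property. Let $(R,V)$ be a minimal pair, where $R$ is a lattice polytope of dimension at most $d$ with a $(V,K)$-flat lattice subdivision. Then for every $c\geq c_0$, the polytope $cR$ has a $(V,\nu+cK)$-flat lattice subdivision in which each proper face of $cR$ is a cell.
\end{lemma}

\begin{proof}
Let $n=\dim R+1$. Place $R$ in the hyperplane $h=1$ of $\R^n$, where $h$ is the last coordinate, and let $C$ be the cone over $R$. The sum $p$ of $n$ affinely independent vertices of $R$ is interior to $C$. Let $\T$ be the product subdivision of $C$ with maximal cells
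$$[0,p]+\gamma,\qquad [p,2p]+\gamma,\qquad 2p+C,$$
where $\gamma$ runs over the facets of $C$. Let $\T'$ be the subdivision of $N_0C=C$ given by Theorem~\ref{relative}, and take $c_0$ larger than the bound on its height.

Intersect $\T'$ with the hyperplane $h=c$. This subdivides $cR$. The vertices are lattice points $v+(c-h(v))g$, with $v$ a vertex of $\T'$ and $g$ a vertex of $R$. By Theorem~\ref{relative}(2), the proper faces of $cR$ are cells. So is the section $R'$ of $2N_0p+C$, which is a lattice translate of $tR$ for an integer $1\leq t\leq c$.

Any other maximal cell comes from a maximal cell $\rho+\gamma$ of $\T'$ in which $\gamma$ is a proper face of $C$. By minimality $V\not\subseteq\lin\gamma$. So some barycentric coordinate of $\bar\rho$ is not constant along $V$. Multiplied by the volume of $\bar\rho$, it is an integral affine function with values in $[0,\nu]$ on the cell. Hence the cell is $(V,\nu)$-flat.

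No cell meets both $R'$ and the boundary of $cR$, because $\T'$ refines $N_0\T$. Pull all vertices that lie in neither set. Every cell meeting $R'$ is now the join of a face of $R'$ with a simplex. Subdivide $R'$ by the dilation of the given subdivision of $R$, and subdivide these joins accordingly.
\end{proof}

\begin{definition}
A pair $(R,V)$ is {\bf flattenable} if there are an admissible $c$ and a number $K$ such that, for every lattice $\Lambda$ of rational points containing the vertices of $R$, the polytope $cR$ has a $(V,K)$-flat subdivision with vertices in $\Lambda$.
\end{definition}

The point is that $c$ and $K$ do not depend on $\Lambda$. For a minimal pair whose polytope is a simplex, they can be chosen to depend only on the type. At the cost of enlarging $K$, we may replace $c$ by any admissible multiple. For a minimal pair, Lemma~\ref{collar} lets us require that the boundary of $cR$ is not subdivided. This makes gluing immediate.

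\begin{lemma}\label{gluing}
For every finite set of flattenable types there are an admissible $c$ and a number $K$ with the following property. Let $\T$ be a lattice triangulation. Let $(F_i,V_i)$ be pairs of these types with $F_i\in\T$, no two of the $F_i$ lying in a common simplex. Then $c\T$ is refined by a lattice triangulation that is $(V_i,K)$-flat on $c\sigma$ whenever $F_i\subseteq\sigma\in\T$.
\end{lemma}

\begin{proof}
Choose $c$ and $K$ so that each $cF_i$ has a $(V_i,K)$-flat lattice subdivision with its boundary intact. Join it with the link of $cF_i$. The cells are flat by (\ref{join}). Then triangulate without new vertices.
\end{proof}

We next replace step (ii) of Theorem~\ref{relative}. Let $\Delta\subset\R^I$ be the convex hull of the unit vectors, where $|I|\geq3$. Let $u\in\Z^I$ be a primitive vector with coordinate sum zero and no zero coordinate. Call a polytope a {\em column} if its vertices lie on at most $|I|-1$ lines parallel to $u$. The columns below are chimneys over simplices, in the terminology of \cite{hpps}.

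\begin{lemma}\label{columns}
For some admissible $c$, the simplex $c\Delta$ has an integral subdivision whose maximal cells are columns and two pyramids $D^+$ and $D^-$. No facet of $D^\pm$ is parallel to $u$, and each of $D^\pm$ has an integral triangulation into columns.
\end{lemma}

The triangulations of the two pyramids are not required to agree on their common facet.

\begin{proof}
Write $u=u^+-u^-$, where $u^\pm\geq0$ have disjoint supports $I^\pm$ and coordinate sum $a$. Regard $u$ as pointing up, and denote projection along $u$ by a bar. The top facets of $\Delta$ are those that omit an index of $I^-$, and the bottom facets omit an index of $I^+$. The facets of $\bar\Delta$ are the simplices $\bar G$, where $G$ runs over the faces of $\Delta$ that omit one index from each of $I^+$ and $I^-$.

Choose an integral linear form $\lambda$ with $\lambda(u)=1$ and an admissible $s\geq|I|$. Let $q$ be a multiple of $N$ that exceeds $|\lambda|$ on $s\Delta$. Then $c=s+2qa$ is admissible. For $x\in s\Delta$ define three points of $c\Delta$ by
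$$x^+=x+2qu^+,\qquad x^-=x+2qu^-,\qquad x^0=x+q(u^++u^-)-\lambda(x)u .$$
They lie on one line parallel to $u$, with $x^0$ strictly between the others, and they are integral when $x$ is. The affine map $x\mapsto x^0$ collapses exactly the direction $u$. So $Q=(s\Delta)^0$ has codimension one in $c\Delta$ and projects injectively. Its projection $\bar Q$ is obtained by shrinking $c\bar\Delta$ towards the interior point $\frac ca\overline{u^+}$.

The region between the boundaries of $c\bar\Delta$ and $\bar Q$ is divided into frusta, one for each $G$. Triangulate them without new vertices. The vertices of a simplex $\delta$ in the frustum of $G$ are projections of points $ce_i$ or $(se_i)^0$ with $e_i\in G$. Lift them to these points to get a simplex $\delta^0$. Use $(se_i)^\pm$ in place of $(se_i)^0$ to get $\delta^\pm$. Then $\delta^+$ lies in the top facet containing $cG$, and $\delta^-$ lies in the bottom one. So the part of $c\Delta$ over $\delta$ is the union of the two columns $\conv(\delta^0\cup\delta^\pm)$.

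Now consider the part of $c\Delta$ above $Q$. Choose an integral point $b\in s\Delta$ with support $I^+$. The simplices $\tau=b*sG$ triangulate the top boundary of $s\Delta$, and each $\tau^+$ lies in the top boundary of $c\Delta$. So the part above $Q$ is divided into the columns $\conv(\tau^0\cup\tau^+)$. Cut each of them along $b^+*(sG)^0$ into the two columns
$$\conv\big((sG)^0\cup\tau^+\big)\qquad\text{and}\qquad b^+*\tau^0 .$$
Keep those of the first kind as cells. Those of the second kind triangulate the pyramid $D^+=b^+*Q$, which we take as a single cell. Since $b^0\in\relint Q$, no facet of $D^+$ is parallel to $u$. Treat the part below $Q$ in the same way, using a point with support $I^-$.
\end{proof}

\begin{theorem}\label{flattenable}
Every minimal pair $(F,V)$ in which $F$ is a simplex is flattenable.
\end{theorem}

\begin{proof}
We use induction on the number $k$ of distinct images of the vertices of $F$ modulo $V$. If these images are affinely independent, as they are for $k\leq2$, apply Theorem~\ref{cayley} with an admissible $c$ and then Lemma~\ref{insertion}.

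Otherwise let $u$ be a primitive integral affine dependence among the images, and let $I$ be its support. Then $|I|\geq3$. Let $A_1,\ldots,A_k$ be the faces spanned by the vertices with a common image. Write $F=F_I*G$, where $F_I$ is the join of the $A_i$ with $i\in I$. Let $y:F_I\to\Delta$ be the affine map that sends $A_i$ to $e_i$.

Take the subdivision of $c\Delta$ in Lemma~\ref{columns}. For an integral polytope $D\subseteq c\Delta$ put
$$\hat D=\{x\in cF_I \,:\, y(x)\in D\}*cG .$$
As $D$ runs over the maximal cells, the $\hat D$ subdivide $cF$. The vertices of $\hat D$ are those of $cG$ and points $\sum_{i\in I}z_iv_i$, with $z$ a vertex of $D$ and $v_i$ a vertex of $A_i$. So they are integer combinations of the vertices of $F$. If $D$ is a column, they have at most $k-1$ images modulo $V$.

Each of $\hat D^\pm$ therefore has a triangulation in which the vertices of every simplex have at most $k-1$ images. The cores of its maximal simplices are flattenable by induction. So $(\hat D^\pm,V)$ is flattenable by Lemma~\ref{gluing}.

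These two pairs are also minimal. A facet of $\hat D^\pm$ either lies in a facet of $cF$ or is pulled back from a facet of $D^\pm$. In the first case it is not parallel to $V$ because $(F,V)$ is minimal. In the second case it is not parallel to the vector $\sum u_iv_i\in V$.

By Lemma~\ref{collar} there are an admissible $c'$ and a number $K$ such that, for every $\Lambda$, both polytopes $c'\hat D^\pm$ have $(V,K)$-flat subdivisions with their boundaries intact. Together with the other cells $c'\hat D$, they subdivide $c'cF$. Triangulate without new vertices. The maximal simplices outside $c'\hat D^\pm$ come from a finite list that does not depend on $\Lambda$, and their vertices have at most $k-1$ images. Their cores are flattenable by induction. A last application of Lemma~\ref{gluing} completes the proof.
\end{proof}

\begin{theorem}\label{congruence}
For all $d$ and $N$ there is a positive integer $c\equiv1\pmod N$ such that $cP$ has a unimodular triangulation for every $d$-dimensional lattice polytope $P$.
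\end{theorem}

\begin{proof}
Suppose the simplices of a lattice triangulation $\T$ have $\rk_\eps\leq r$, where $r\geq1$. By Lemma~\ref{cores}(1) and Theorem~\ref{flattenable}, Lemma~\ref{gluing} applies to the cores of the critical simplices. By Lemma~\ref{cores}(2), it refines an admissible dilation of $\T$ to a lattice triangulation with $\rk_{\eps'}\leq r-1$. The dilation factor and $\eps'$ depend only on $d$, $N$ and $\eps$.

Start with any lattice triangulation of $P$, with $r=d$ and $\eps=1$. After $d$ steps all ranks are zero. By (\ref{rankzero}), all volumes are then bounded in terms of $d$ and $N$. Apply Lemma~\ref{bounded} with an admissible factor. The product of the factors used is admissible and does not depend on $P$.
\end{proof}

\section{All large dilations}\label{allsection}

We now produce the modulus to which Theorem~\ref{congruence} will be applied. It is essential that the constants in the next theorem do not depend on $Q$.

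\begin{theorem}\label{mixing}
For every $d$ there are positive integers $N$ and $H$ with the following property. If $P,Q\subset\R^d$ are $d$-dimensional lattice polytopes and $Q$ has a unimodular triangulation, then so does $qNP+tQ$ for all integers $q\geq1$ and $t>qH$.
\end{theorem}

\begin{proof}
In this proof ``bounded'' refers to a bound that depends only on $d$. Let $h$ be the last coordinate on $\R^{d+1}$, and put
$$U=(P\times\{0\})+\cone(Q\times\{1\}).$$
The section of $qNU$ at $h=t$ is $qNP+tQ$.

(i) {\em A product subdivision.} The homogenization of $U$ is the cone over the Cayley sum of $P$ and $Q$. Pull the vertices of $P$ in this polytope. Each cell is then the join of a lattice simplex in $P$ with a face of $Q$. Refine the faces of $Q$ by its unimodular triangulation. This gives a lattice product subdivision of $U$ of height zero in which all cones are unimodular. By Theorem~\ref{relative}, $N_0U$ has a lattice product subdivision with unimodular cones, bounded relative volumes and bounded height.

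(ii) {\em Making the cells unimodular.} Homogenizing this subdivision gives a simplicial fan in $\R^{d+2}$. Its generators are $(v,1)$ for the vertices $v$, and $(g,0)$ for the generators $g$ of the cones $\gamma$. Since $\gamma$ is unimodular, the multiplicity of the cone over $\rho+\gamma$ is the relative volume of that cell.

Resolve the fan in the usual way \cite{kkms}. As long as some cone with generators $w_i$ is not unimodular, make a stellar subdivision at a primitive lattice vector $\sum x_iw_i$ with $0\leq x_i<1$. A maximal cone that is subdivided is replaced by cones of smaller multiplicity. So each final cone has a bounded number of ancestors, and both $h$ and the homogenizing coordinate are bounded on its generators. The cones at infinity are unimodular, so they are never subdivided.

We obtain a product subdivision of $N_0U$ of bounded height whose vertices $v$ have bounded denominators $b_v$. For each maximal cell $\rho+\gamma$, the vectors $(b_vv,b_v)$ and $(g,0)$ form a basis of $\Z^{d+2}$. Expanding a vector $(x,0)$ in this basis shows that
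\begin{equation}\label{split}
\Z^{d+1}=(\Z^{d+1}\cap\lin\rho)\oplus(\Z^{d+1}\cap\lin\gamma).
\end{equation}
It also shows that $\Z^{d+1}\cap\lin\rho$ lies in the group generated by the edge vectors of $\rho$. Let $N_1$ be a common multiple of all possible denominators. Then each $N_1\rho$ is a lattice simplex of volume at most $N_1^{d+1}$.

By Lemma~\ref{bounded}, the complex of these simplices has a unimodular refinement after dilation by a fixed $N_2$. Put $N=N_0N_1N_2$, and let $H$ bound the height of the induced subdivision of $NU$. Dilate by $q$ and refine the simplices unimodularly once more. Dilating or refining $\rho$ does not affect (\ref{split}). So $qNU$ has a lattice product subdivision of height at most $qH$ with the following property: in each maximal cell $\rho+\gamma$, the edge vectors of $\rho$ and the generators of $\gamma$ together generate $\Z^{d+1}$.

(iii) {\em The section at $h=t$.} Since $t>qH$, the maximal cells of the section come from the maximal cells $\rho+\gamma$ with $\gamma\neq0$. Write $\gamma$ as the cone over a unimodular simplex $\Gamma$ at $h=1$. The section of $\rho+\gamma$ is the convex hull of the lattice simplices
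$$v+(t-h(v))\Gamma,\qquad v \text{ a vertex of }\rho .$$
Triangulate the whole section without new vertices. A maximal simplex is then a join of simplices $v+(t-h(v))\Gamma_v$, one for each vertex $v$ of $\rho$. Here the $\Gamma_v$ are faces of $\Gamma$ with $\bigoplus_v\lin\Gamma_v=\lin\Gamma$. The edges of the $\Gamma_v$ therefore connect all vertices of $\Gamma$, so their edge vectors generate $\Z^{d+1}\cap\lin\Gamma$.

For each fixed $v$, the simplices $v+(t-h(v))\Gamma$ form a dilated complex of unimodular simplices. These complexes are disjoint. Refine each of them unimodularly, and refine the joins accordingly.

Consider a maximal simplex of the result. Its edges within the factors of the join generate $\Z^{d+1}\cap\lin\Gamma$. Its other edges are congruent to the edges of $\rho$ modulo $\lin\gamma$. Together with one generator $g$ of $\gamma$, its edge vectors thus generate $\Z^{d+1}$. Since $h(g)=1$ and $h$ vanishes on the edge vectors, the simplex is unimodular.
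\end{proof}

\begin{theorem}\label{main}
For every $d$ there is an integer $m_d$ such that $mP$ has a unimodular triangulation for every $d$-dimensional lattice polytope $P$ and every integer $m\geq m_d$.
\end{theorem}

\begin{proof}
Take $N$ and $H$ from Theorem~\ref{mixing}. Then take $c\equiv1\pmod N$ from Theorem~\ref{congruence}, and put $m_d=c(N+cH)+1$. Let $m\geq m_d$. Since $c$ and $N$ are coprime, there is a $q$ with $1\leq q\leq c$ and $qN\equiv m\pmod c$. The integer $t=(m-qN)/c$ satisfies $t>cH\geq qH$. Theorem~\ref{mixing}, applied to $P$ and $Q=cP$, gives a unimodular triangulation of $qNP+tcP=mP$.
\end{proof}

\begin{remark}
Theorem~\ref{main} answers Question~\ref{question} as it is worded, with no regularity requirement. The blocks in Theorem~\ref{cayley} are subdivided by separate convex functions, and we do not assert that the final triangulation is regular. In particular, the theorem makes no claim about squarefree initial ideals of the toric ideal of $\A_m$. We have not estimated $m_d$.
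\end{remark}

\end{document}
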